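\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\F}{\mathbf F}
\newcommand{\PP}{\mathbf P}
\newcommand{\cO}{\mathcal O}
\newcommand{\Car}{\mathsf C}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Zariski's problem in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that over every algebraically closed field of characteristic $2$
there are stably rational varieties that are not rational, and not even ruled.
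This answers Zariski's cancellation problem for rational function fields in the
characteristic to which the construction of Beauville, Colliot-Th\'el\`ene,
Sansuc and Swinnerton-Dyer does not apply. First, we single out a class of
integral representations of finite groups, called wide lattices, and find wide
stably free modules over certain quaternion orders. Then, using the Cartier
operator, we show that a family of tori over a curve has nonruled total space
if its character lattice is wide and its ramification is of a simple tame kind.
Finally, we build such a family, stably rational over the projective line, from
an unramified covering of an ordinary curve of genus $4$.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $K$ be a finitely generated extension of an algebraically closed field $k$,
and suppose that $K$ becomes purely transcendental over $k$ after some
independent variables are adjoined. Is $K$ itself purely transcendental? This
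question goes back to Zariski (1949); see \cite{Seg50}, \cite{Nag67}. In
transcendence degree at most $2$ the answer is affirmative in all
characteristics, by L\"uroth's theorem and Castelnuovo's criterion
\cite{Zar58}. Beauville, Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer
\cite{BCSS85} found counterexamples of transcendence degree $3$, and
Shepherd-Barron \cite{SB04} lowered the number of variables needed for them.
Recently Tschinkel and Zhang \cite{TZ26} have found stably rational smooth
cubic threefolds in characteristic $0$; see also \cite{GX26}.

None of these results covers characteristic $2$. The examples of \cite{BCSS85}
are given by equations $y^2-a(t)z^2=P(x,t)$, and their nonrationality is proved
by means of Prym varieties; both steps assume that $2$ is invertible. Smooth
cubic threefolds are nonrational in characteristic $2$ as well \cite{Ciu24},
but we know of none that is stably rational there. The other usual obstructions
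in positive characteristic, such as regular differential forms or unramified
cohomology, vanish on stably rational varieties. We have found no counterexample
over an algebraically closed field of characteristic $2$ in the literature. The
purpose of this paper is to give one.

In Section \ref{lattices} we define wide lattices and prove that a certain
quotient of the integral group ring of a large generalized quaternion group has
a wide stably free module of rank one. Nonfree stably free modules in this
setting were discovered by Swan \cite{Swa62}. The idea of producing many of them
from the mass formula is due to Vign\'eras \cite{Vig76} and Swan \cite{Swa83}.
We compare that count with the number of modules that are not wide.

In Section \ref{nonruled} we prove a criterion for nonruledness of a field of
monomial invariants. The argument is a variant of the Noether--Fano method,
cf.\;\cite{IM71}, written in terms of valuations so that resolution of
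singularities is not needed. The multiplicity estimate it requires is obtained
by extracting Frobenius roots, a standard device in the comparison of $F$-pure
and log canonical singularities, cf.\;\cite{HW02}.

The quaternion groups of Section \ref{lattices} are $2$-groups. In
characteristic $2$ they cannot act tamely on a curve with rational quotient, so
the criterion does not apply to them directly. In Section \ref{two} we get
around this by realizing them as groups of \emph{unramified} coverings of a
cyclic triple covering of $\PP^1$ and passing to the Weil restriction. This
gives the main result, Theorem \ref{main}. The dimension of our examples is very
large, and we do not decide whether threefold examples exist in characteristic
$2$.

\vskip 2mm
\noindent{\it Notation, conventions and standard facts}
\vskip 1mm

\noindent
Throughout, $k$ is an algebraically closed field of characteristic $p>0$. A
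{\it function field} is a finitely generated extension of $k$.
\begin{enumerate}[\hskip 5mm ---]
\item A function field is {\it rational} if it is purely transcendental over
$k$, and {\it stably rational} if some purely transcendental extension of it is
rational. It is {\it ruled} if it has the form $K_0(s)$, where
$k\subseteq K_0$ and $s$ is transcendental over $K_0$.
\item For a finite group $\Gamma$, a {\it $\Gamma$-lattice} is a
$\Z[\Gamma]$-module $M$ that is free of finite rank over $\Z$. We put
$M^*:=\Hom(M,\Z)$.
\item For a field $L$, we denote by $L[M]$ the group algebra of $M$, with basis
$x^w$, $w\in M$, and by $L(M)$ its field of fractions. If $f=\sum c_wx^w$, then
$\supp f:=\{w\mid c_w\neq0\}$. An action of $\Gamma$ on $L$ is extended to
$L(M)$ by $\gamma(cx^w):=\gamma(c)x^{\gamma w}$.
\end{enumerate}
If $\Gamma$ acts faithfully on $L$, then $L(M)^\Gamma$ is the field of rational
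functions on the $L^\Gamma$-torus with character lattice $M$.

Let $E$ be a function field of transcendence degree $d$. A valuation $v$ of $E$
is called {\it divisorial} if it is the order of vanishing along a prime divisor
on a smooth, not necessarily complete, model of $E$. The extensions of such a
valuation to a finite extension of $E$, normalized to have value group $\Z$, are
divisorial. An {\it $l$-canonical form} on $E$ is an element of
$(\Omega^d_{E/k})^{\otimes l}$. For such a form $\eta$ we put
\[
A_v(\eta):=\ord_v(\eta)+l,
\]
where $\ord_v(\eta)$ is the order of $\eta$ along the divisor. The function
$A_v$ is additive on products of forms, and $A_v(g\eta)=v(g)+A_v(\eta)$ for
$g\in E$. Writing each $g_i\in E^\times$ as a unit times a power of a
uniformizer, we obtain
\begin{equation}\label{log}
A_v\Big(\frac{dg_1}{g_1}\wedge\dots\wedge\frac{dg_d}{g_d}\Big)\geqslant0 .
\end{equation}

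Suppose that $v$ has a center $Z$ on a smooth model and that a canonical form
$\omega$ is regular at the generic point of $Z$. Applying \eqref{log} to local
coordinates at a general point of $Z$, the first $\operatorname{codim}Z$ of
which define $Z$, we get
\begin{equation}\label{codim}
A_v(\omega)\geqslant\operatorname{codim}Z .
\end{equation}

Let $E/K$ be a Galois extension of function fields. The pluricanonical forms on
$K$ are identified with the invariant pluricanonical forms on $E$. If $v$ lies
over a divisorial valuation $v'$ of $K$ and the order $e$ of its inertia group
is prime to $p$, then Hurwitz's formula reads
\begin{equation}\label{tame}
A_v(\eta)=eA_{v'}(\eta)\quad\text{for every pluricanonical form $\eta$ on $K$.}
\end{equation}

We denote by $\Car\colon\Omega^d_{E/k}\to\Omega^d_{E/k}$ the Cartier operator;
see \cite[Sect.\;1.3]{BK05}. It is additive, satisfies
$\Car(g^p\omega)=g\Car(\omega)$, and preserves regularity at every point of a
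smooth model. If $y_1,\dots,y_d$ is a separating transcendence basis and
$\omega=\bigwedge dy_i/y_i$, then for $a\in\Z^d$,
\begin{equation}\label{cartier}
\Car(y^a\omega)=
\begin{cases}y^{a/p}\omega&\text{if }a\in p\Z^d,\\0&\text{otherwise.}\end{cases}
\end{equation}

\section{Wide lattices, quaternion orders, stably free modules}\label{lattices}

\begin{definition}\label{wide}
A nonzero $\Gamma$-lattice $M$ is called {\it wide} if
\begin{enumerate}[\hskip 3mm\rm(i)]
\item some element of $\Gamma$ acts on $M$ as $-1$;
\item for all nonzero $w\in M$ and nonzero $u\in M^*$ there is
$\gamma\in\Gamma$ such that $u(\gamma w)\geqslant5$.
\end{enumerate}
\end{definition}

Let $m\geqslant2$ be a power of $2$ and let $\zeta\in\mathbf C$ be a primitive
root of unity of order $4m$. The field $F:=\Q(\zeta+\zeta^{-1})$ is totally
real, of degree $m$ and discriminant $D=(2m)^m/2\geqslant m^m$. Let $R$ be its
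ring of integers. Inside Hamilton's quaternions consider
\[
B:=\Q(\zeta)\oplus\Q(\zeta)j,\qquad
\Lambda:=\Z[\zeta]\oplus\Z[\zeta]j,\qquad G:=\langle\zeta,j\rangle .
\]
The group $G$ is generalized quaternion of order $8m$. The elements $\zeta^a$
and $\zeta^aj$, $0\leqslant a<2m$, form a $\Z$-basis $\mathcal B$ of $\Lambda$,
and $G=\pm\mathcal B$. Left $\Lambda$-modules are regarded as $G$-modules.

The algebra $B$ is the quaternion division algebra $(-1,-1)_F$. It is ramified
at the $m$ real places of $F$ and split at the places of odd residue
characteristic. There is only one place over $2$, and the number of ramified
places is even. Hence $B$ is split at all finite places.

Fix a maximal order $\cO\supseteq\Lambda$. A hat denotes tensoring with
$\widehat\Z$, and the superscript $1$ denotes the group of elements of reduced
norm $1$. We shall use two classical theorems.
\begin{enumerate}[\hskip 3mm\rm(a)]
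\item {\it Eichler's mass formula}, in the form expressing that the Tamagawa
number of $B^1$ is $1$; see \cite[Chaps.\;III and V]{Vig80}. The set
$\Sigma:=\widehat\cO^1\backslash\widehat B^1/B^1$ is finite, and
\begin{equation}\label{mass}
\sum_{[\alpha]\in\Sigma}\frac1{|B^1\cap\alpha^{-1}\widehat\cO^1\alpha|}
=\frac{|\zeta_F(-1)|}{2^m}=\frac{D^{3/2}\zeta_F(2)}{(4\pi^2)^m}.
\end{equation}
\item {\it Strong approximation}; see \cite[Theorem 7.12]{PR94}. The group
${\rm SL}_2(B)$ of $(2\times2)$-matrices over $B$ of reduced norm $1$ is dense
in ${\rm SL}_2(\widehat B)$. This applies because the corresponding simple
algebraic group is simply connected and noncompact at the real places.
\end{enumerate}

For $\alpha\in\widehat B^1$ put
\[
M_\alpha:=\widehat\Lambda\alpha\cap B,\qquad
I_\alpha:=\widehat\cO\alpha\cap B=\cO M_\alpha .
\]
These are lattices of rank $4m$ in $B$.

\begin{lemma}\label{many}\

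\begin{enumerate}[\hskip 3mm\rm(i)]
\item $M_\alpha\oplus\Lambda\simeq\Lambda\oplus\Lambda$ for every
$\alpha\in\widehat B^1$.
\item The left $\cO$-modules $I_\alpha$ represent more than
$(2^{-7}m^{3/2})^m$ isomorphism classes.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The stabilizer of the module of rows $\widehat\Lambda^2$ is open in
${\rm SL}_2(\widehat B)$. By (b), ${\rm diag}(\alpha,1)=\kappa g$, where
$\kappa$ lies in this stabilizer and $g\in{\rm SL}_2(B)$. Then
$M_\alpha\oplus\Lambda=\widehat\Lambda^2g\cap B^2=\Lambda^2g$.

(ii) The isomorphism class of $I_\alpha$ depends only on $[\alpha]\in\Sigma$.
Fix $\alpha$ and suppose that $I_{\alpha'}\simeq I_\alpha$. Then
$\alpha'=\kappa'\alpha b'$ with $\kappa'\in\widehat\cO^\times$ and
$b'\in B^\times$, and taking reduced norms shows that $\nrd b'\in R^\times$.
Let $\alpha''=\kappa''\alpha b''$ be another such element. If
$\nrd b''=\varepsilon^2\nrd b'$ with $\varepsilon\in R^\times$, then
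\[
\alpha''=(\varepsilon\kappa''\kappa'^{-1})\,\alpha'\,
(\varepsilon^{-1}b'^{-1}b'')\in\widehat\cO^1\alpha'B^1 .
\]
So each isomorphism class arises from at most $|R^\times/R^{\times2}|=2^m$
elements of $\Sigma$. By \eqref{mass}, $|\Sigma|\geqslant(m^{3/2}/4\pi^2)^m$.
The claim follows because $8\pi^2<2^7$.
\end{proof}

\begin{lemma}\label{few}
The modules $I_\alpha$ for which the $G$-lattice $M_\alpha$ is not wide
represent fewer than $(2^{23}m)^m$ isomorphism classes.
\end{lemma}

\begin{proof}
Suppose that $M_\alpha$ is not wide. As $-1\in G$, there are nonzero
$w_0\in M_\alpha$ and $u\in M_\alpha^*$ such that $|u(gw_0)|\leqslant4$ for all
$g\in G$. The map
\[
M_\alpha\to\Lambda,\qquad
w\mapsto\sum_{g\in\mathcal B}u(g^{-1}w)g=\frac12\sum_{g\in G}u(g^{-1}w)g,
\]
is nonzero and $G$-equivariant. It is therefore right multiplication by an
element $b\in B^\times$. The element $\xi:=w_0b\in\Lambda$ is nonzero, and its
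coordinates in $\mathcal B$ lie in $[-4,4]$. The module $I_\alpha$ is isomorphic
to $I_\alpha b$, which is a left ideal of $\cO$ containing $\xi$.

There are fewer than $9^{4m}$ possibilities for $\xi$. Fix one of them. The
trace of $\nrd\xi$ over $\Q$ is $m$ times the sum of the squares of the
coordinates of $\xi$, so it is at most $64m^2$. As $\nrd\xi$ is totally
positive, the inequality of arithmetic and geometric means gives
\begin{equation}\label{norm}
{\rm N}_{F/\Q}(\nrd\xi)\leqslant(64m)^m .
\end{equation}

Let $\mathfrak p$ be a prime of $R$ of norm $q$. Since
$\cO_{\mathfrak p}\simeq{\rm Mat}_{2\times2}(R_{\mathfrak p})$, the left ideals
of $\cO_{\mathfrak p}$ containing $\xi$ correspond bijectively to the submodules
of
\[
R_{\mathfrak p}^2/R_{\mathfrak p}^2\xi\simeq
R/\mathfrak p^{a}\oplus R/\mathfrak p^{c},\qquad
a+c=\ord_{\mathfrak p}(\nrd\xi).
\]
Such a submodule is determined by its projection to the first summand, its
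intersection with the second summand, and a homomorphism from the projection to
the quotient of the second summand by the intersection. So there are at most
$(a+1)(c+1)q^{\min(a,c)}$ of them. This number never exceeds $4q^{a+c}$, and it
does not exceed $q^{a+c}$ if $q\geqslant4$. At most $2m$ primes of $R$ have norm
less than $4$. By \eqref{norm}, at most $16^m(64m)^m$ left ideals of $\cO$
contain $\xi$. It remains to note that $9^4\cdot16\cdot64<2^{23}$.
\end{proof}

\begin{theorem}\label{exist}
If $m\geqslant2^{60}$, then there is a wide $G$-lattice $M_0$ such that
$M_0\oplus\Lambda\simeq\Lambda\oplus\Lambda$.
\end{theorem}

\begin{proof}
For such $m$ we have $2^{-7}m^{3/2}\geqslant2^{23}m$, so this follows from
Lemmas \ref{many} and \ref{few}.
\end{proof}

\section{Nonruled fields of monomial invariants}\label{nonruled}

In this section a finite group $\Gamma$ acts faithfully on a smooth connected
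projective curve $C$ over $k$, and $M$ is a wide $\Gamma$-lattice of rank $r$.
Put
\[
L:=k(C),\qquad E:=L(M),\qquad K:=E^\Gamma .
\]

\begin{theorem}\label{criterion}
Assume that $p\neq3$, $r\geqslant2$, and
\begin{enumerate}[\hskip 3mm\rm(i)]
\item the genus of $C$ is positive;
\item the $\Gamma$-stabilizer of every point of $C$ has order $1$ or $3$;
\item $\rk(1-\sigma)M\geqslant4$ for every $\sigma\in\Gamma$ of order $3$.
\end{enumerate}
Then $K$ is not ruled.
\end{theorem}

The proof needs some notation and three lemmas. Let $x_1,\dots,x_r$ be the
monomials corresponding to a basis of $M$. For a separating element $t$ of
$L/k$ put
\[
\tau:=\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_r}{x_r},\qquad
\omega_t:=\frac{dt}{t}\wedge\tau .
\]
Up to sign, $\tau$ does not depend on the basis. Given a divisorial valuation
$v$ of $E$, define
\[
v_0\Big(\sum c_wx^w\Big):=\min_w v(c_wx^w)
\qquad\text{for }\sum c_wx^w\in L[M].
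\]
By Gauss's lemma, $v_0(f_1f_2)=v_0(f_1)+v_0(f_2)$.

\begin{lemma}\label{frob}
Let $q$ be a power of $p$, and let $\Phi\in L[M]$ be a nonzero element whose
support maps injectively to $M/qM$. Then
\[
v(\Phi)-v_0(\Phi)\leqslant(q-1)A_v(\omega_t).
\]
\end{lemma}

\begin{proof}
First we show that for every nonzero canonical form $\omega$ on $E$,
\begin{equation}\label{drop}
A_v(\Car\omega)\geqslant A_v(\omega)/p .
\end{equation}
Let $\pi$ be a uniformizer of $v$ and put $b:=\lceil A_v(\omega)/p\rceil$. Then
$\ord_v\omega\geqslant p(b-1)$, so $\omega=\pi^{p(b-1)}\omega'$ with $\omega'$
regular at $v$. Hence $\Car\omega=\pi^{b-1}\Car\omega'$ has order at least
$b-1$. This proves \eqref{drop}.

Let $q=p^\nu$ and $\Phi=\sum c_wx^w$. As $t$ is separating, we can write
$c_w=\sum_{i=0}^{q-1}t^ic_{w,i}^q$ with $c_{w,i}\in L$. By \eqref{cartier} and
the assumption on the support,
\[
\Car^\nu(t^{-i}x^{-w}\Phi\,\omega_t)=c_{w,i}\,\omega_t
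\qquad\text{for }w\in\supp\Phi,\ 0\leqslant i<q .
\]
Applying \eqref{drop} $\nu$ times, we obtain
\[
q\big(v(c_{w,i})+A_v(\omega_t)\big)\geqslant v(\Phi)-v(t^ix^w)+A_v(\omega_t),
\]
that is, $v(t^ic_{w,i}^qx^w)\geqslant v(\Phi)-(q-1)A_v(\omega_t)$. Since
$c_wx^w$ is the sum of these elements over $i$, it satisfies the same
inequality.
\end{proof}

Let $f\in L[M]^\Gamma$ and $f\notin L$. The support of $f$ is $\Gamma$-stable,
hence symmetric about $0$, and it contains a nonzero element. Put
\begin{equation}\label{h}
h(u):=\max_{w\in\supp f}u(w)\quad\text{for }u\in M^*,\qquad
h:=\min_{u\neq0}h(u).
\end{equation}
By Definition \ref{wide}, $h$ is a positive integer.

\begin{lemma}\label{mult}
$v(f)\leqslant v_0(f)+\tfrac12hA_v(\omega_t)$ for every divisorial valuation $v$
of $E$ and every separating element $t$ of $L/k$.
\end{lemma}

\begin{proof}
Choose $u_0\neq0$ with $h(u_0)=h$. For a power $q$ of $p$ put
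$b:=\lfloor2q/h\rfloor$. Every $w\in\supp f^b$ is a sum of $b$ elements of
$\supp f$, so $|u_0(\gamma w)|\leqslant bh\leqslant2q$ for all
$\gamma\in\Gamma$. If two elements of $\supp f^b$ differ by $qw'$ with
$w'\in M$, then $u_0(\gamma w')\leqslant4$ for all $\gamma$. As $M$ is wide,
$w'=0$. Thus Lemma \ref{frob} applies to $f^b$ and gives
\[
b\big(v(f)-v_0(f)\big)\leqslant(q-1)A_v(\omega_t).
\]
Now divide by $q$ and let $q$ tend to infinity.
\end{proof}

\begin{lemma}\label{inertia}
If $\sigma\in\Gamma$ lies in the inertia group of $v$, then
$A_v(\omega_t)\geqslant\rk(1-\sigma)M$.
\end{lemma}

\begin{proof}
Since $\sigma$ preserves $v$, the monomial $x^w$ is a $v$-unit for every
$w\in(1-\sigma)M$. Since $\sigma$ acts trivially on the residue field, the
residue of $x^w$ is $1$ for every $w\in(1-\sigma)^2M$. Let $M'$ be the
saturation of $(1-\sigma)^2M$ in $M$. Its rank $l$ is equal to
$\rk(1-\sigma)M$, because $\sigma$ has finite order.

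Choose a basis of $M$ whose first $l$ elements form a basis of $M'$. For
$i\leqslant l$ the element $x_i$ is a $v$-unit, and its residue is a root of
unity $\lambda_i\in k$. We have
\[
\frac{dx_i}{x_i}=\frac{x_i-\lambda_i}{x_i}\cdot
\frac{d(x_i-\lambda_i)}{x_i-\lambda_i},\qquad v(x_i-\lambda_i)\geqslant1 .
\]
The claim now follows from \eqref{log}.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{criterion}}]
Suppose that $K=K_0(s)$ with $k\subseteq K_0$ and $s$ transcendental over $K_0$.
The places of $K/K_0$ are divisorial valuations of $K$. If $\omega_0$ is a
nonzero canonical form on $K_0$, then $\omega_0\wedge ds$ has order $0$ at the
finite places and order $-2$ at infinity. Consequently, for $l>0$, every nonzero
$l$-canonical form on $K$ has a pole at some place of $K/K_0$. We shall
construct one that has no such pole.

The units of the factorial ring $L[M]$ are the elements $cx^w$ with
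$c\in L^\times$. As $M^\Gamma=0$, the invariant units lie in $L$. The
transcendence degree of $K_0$ is $r\geqslant2$, so there is
$\varphi\in K_0\setminus L$. It is not a unit of $L[M]$. Choose a prime element
of $L[M]$ that occurs in $\varphi$ with nonzero exponent, and let $f$ be the
product of its images under all elements of $\Gamma$. Then $f\in L[M]^\Gamma$
and $f\notin L$. Since $\varphi$ is invariant,
\begin{equation}\label{factors}
\text{every prime factor of $f$ occurs in $\varphi$ with nonzero exponent.}
\end{equation}
Define $h(u)$ and $h$ by \eqref{h}, and put $n:=|\Gamma|$.

Fix a nonzero term $c_wx^w$ of $f$ and put
$a:=\prod_{\gamma\in\Gamma}\gamma(c_wx^w)$. This is an invariant unit of $L[M]$,
so $a\in L^\Gamma$. Each factor is a term of $f$, whence
\begin{equation}\label{a}
v(a)\geqslant n\,v_0(f)\qquad\text{for every divisorial valuation $v$ of $E$.}
\end{equation}
By (i), there is a nonzero regular $1$-form $\theta$ on $C$. The form
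\[
\eta:=\frac{a}{f^n}\,
\Big(\bigotimes_{\gamma\in\Gamma}\gamma(\theta\wedge\tau)\Big)^{\otimes h}
\]
is invariant, so it is a nonzero $hn$-canonical form on $K$. Note that
$\gamma(\theta\wedge\tau)=\pm\gamma(\theta)\wedge\tau$.

Let $v$ be a divisorial valuation of $E$ lying over a place of $K/K_0$, and let
$e$ be the order of its inertia group. We shall show that $e\in\{1,3\}$ and
\begin{equation}\label{goal}
A_v(\eta)\geqslant ehn .
\end{equation}
By \eqref{tame}, this means that $\eta$ has no pole at the place in question.

\smallskip
{\it Case} 1: {\it $v$ is trivial on $L$.} Then $L$ embeds in the residue field
of $v$, so $e=1$. Choose any separating element $t$ of $L/k$ and put
$A:=A_v(\omega_t)$; by \eqref{log}, $A\geqslant0$. Each
$\gamma(\theta\wedge\tau)$ lies in $L^\times\omega_t$, and $v(a)=0$. Define
$u\in M^*$ by $u(w):=v(x^w)$. Then $v_0(f)=-h(u)$, and Lemma \ref{mult} gives
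\begin{equation}\label{hor}
\frac1nA_v(\eta)=hA-v(f)\geqslant\frac12hA+h(u).
\end{equation}
If $u\neq0$, then $h(u)\geqslant h$ and \eqref{goal} follows.

If $u=0$, then $v$ is nonnegative on $L[M]$, and its center is a nonzero prime
ideal $\mathfrak q$. If the height of $\mathfrak q$ is at least $2$, then
$A\geqslant2$ by \eqref{codim}, applied to the smooth model
$C\times\mathbf G_m^r$. So \eqref{hor} again yields \eqref{goal}. If the height
of $\mathfrak q$ is $1$, then $v$ is the $\mathfrak q$-adic valuation and $A=1$.
Since $v$ is trivial on $K_0$, we have $v(\varphi)=0$, and therefore $v(f)=0$ by
\eqref{factors}. The equality in \eqref{hor} now gives $A_v(\eta)=hn$.

\smallskip
{\it Case} 2: {\it $v$ is nontrivial on $L$.} Then $v$ is centered at a closed
point of $C$. Its inertia group fixes this point, so $e\in\{1,3\}$ by (ii). Let
$t$ be a uniformizer at this point and put $A:=A_v(\omega_t)\geqslant0$. Every
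$\gamma(\theta)$ is regular on $C$, so
\[
A_v\big(\gamma(\theta\wedge\tau)\big)\geqslant v(t)+A\geqslant1+A .
\]
By Lemma \ref{mult} and \eqref{a}, we have $v(a/f^n)\geqslant-\frac12hnA$.
Hence
\[
A_v(\eta)\geqslant hn\big(1+\tfrac12A\big).
\]
If $e=1$, this implies \eqref{goal}. If $e=3$, then $A\geqslant4$ by (iii) and
Lemma \ref{inertia}, and \eqref{goal} holds as well.

\smallskip
Thus $\eta$ has no pole at any place of $K/K_0$, which is impossible.
\end{proof}

\section{Stably rational fields in characteristic two}\label{two}

From now on $p=2$. Fix $m\geqslant2^{60}$, and let $G$, $\Lambda$ and $M_0$ be
as in Section \ref{lattices}. Let $z$ be a coordinate on $\PP^1$, and let $C_0$
be the smooth projective model of the curve
\[
y^3=PQ^2,\qquad P:=z^3+z+1,\quad Q:=z^3+z^2+1 .
\]
The map $C_0\to\PP^1$ is a cyclic covering of degree $3$, branched exactly at
the six roots of $PQ$. So the genus of $C_0$ is $4$.

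\begin{lemma}\label{ordinary}
The group ${\rm H}^1(C_0,\F_2)$ has dimension $4$ over $\F_2$, and
$\Gal(C_0/\PP^1)$ fixes none of its nonzero elements.
\end{lemma}

\begin{proof}
Put $y':=PQ/y$. Then $y'^2=Py$ and $y^2=Qy'$. The forms $dz/y$, $z\,dz/y$,
$dz/y'$, $z\,dz/y'$ are a basis of the space of regular $1$-forms on $C_0$. From
$1/y=P/y'^2$, $1/y'=Q/y^2$ and \eqref{cartier} we find
\begin{alignat*}{2}
\Car(dz/y)&=(1+z)\,dz/y',&\qquad\Car(z\,dz/y)&=dz/y',\\
\Car(dz/y')&=z\,dz/y,&\qquad\Car(z\,dz/y')&=(1+z)\,dz/y .
\end{alignat*}
So $\Car$ is bijective on this space. By duality, the Frobenius map is bijective
on ${\rm H}^1(C_0,\cO_{C_0})$. By Artin--Schreier theory, the \'etale cohomology
group ${\rm H}^1(C_0,\F_2)$ is the group of its fixed points, and hence has
dimension $4$; see \cite{Ser58}. The second claim holds because the subspace of
Galois invariants in ${\rm H}^1(C_0,\cO_{C_0})$ is
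${\rm H}^1(\PP^1,\cO_{\PP^1})=0$.
\end{proof}

\begin{lemma}\label{cover}
There are a connected unramified covering $C\to C_0$ that is Galois over
$\PP^1$, an element $\sigma$ of order $3$ in $\Gamma:=\Gal(C/\PP^1)$, and an
epimorphism $\rho$ from $H:=\Gal(C/C_0)$ to $G$ with the following property. If
$\rho_i(g):=\rho(\sigma^{-i}g\sigma^i)$, then
\[
(\rho_0,\rho_1,\rho_2)\colon H\to G^3
\]
is injective, and its image contains $\{\pm1\}^3$.
\end{lemma}

\begin{proof}
By Lemma \ref{ordinary}, the Galois action makes ${\rm H}^1(C_0,\F_2)$ a
two-dimensional vector space over $\F_4$. Let $V$ be the $\F_2$-span of an
$\F_4$-basis. Any two of the three Galois conjugates of $V$ meet only in $0$.

By Shafarevich's theorem, the maximal pro-$2$ quotient $\Pi$ of the fundamental
group of a smooth connected projective curve over $k$ is a free pro-$2$ group;
see \cite{Sha47}, \cite{Cre84}. Apply this to $C_0$. The Frattini quotient of
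$G$ is $(\Z/2)^2$. Hence the epimorphism $\Pi\to(\Z/2)^2$ given by a basis of
$V$ lifts to a homomorphism $\Pi\to G$, which is surjective by Burnside's basis
theorem. It defines an unramified $G$-covering of $C_0$.

Let $C$ be the Galois closure of this covering over $\PP^1$, and let
$\rho\colon H\to G$ be the restriction map. The field $k(C)$ is the compositum
of three conjugate unramified $G$-extensions of $k(C_0)$. So $C\to C_0$ is
unramified and $H$ is a normal $2$-subgroup of index $3$ in $\Gamma$. Take any
$\sigma\in\Gamma$ of order $3$. Then $(\rho_0,\rho_1,\rho_2)$ is injective.

For $a\neq b$, the map $(\rho_a,\rho_b)\colon H\to G^2$ induces a surjection
onto the Frattini quotient of $G^2$, by the choice of $V$. It is therefore
surjective. Choose $g,g'\in H$ such that
\[
\rho_0(g)=\zeta^m,\quad\rho_1(g)=1,\qquad\rho_0(g')=j,\quad\rho_2(g')=1 .
\]
The commutator of $\zeta^m$ and $j$ is $-1$, so the commutator of $g$ and $g'$
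maps to $(-1,1,1)$. Conjugating it by the powers of $\sigma$, we obtain
generators of $\{\pm1\}^3$.
\end{proof}

Regard $M_0$ and $\Lambda$ as $H$-lattices by means of $\rho$, and put
\[
M:={\rm Ind}_H^\Gamma M_0,\qquad\Lambda':={\rm Ind}_H^\Gamma\Lambda,\qquad
r:=\rk M=\rk\Lambda'=12m .
\]
Thus $M=M_0\oplus M_1\oplus M_2$, where $M_i=\sigma^iM_0$ is a copy of $M_0$ on
which $H$ acts through $\rho_i$.

\begin{lemma}\label{induced}
The $\Gamma$-lattice $M$ is wide.
\end{lemma}

\begin{proof}
By Lemma \ref{cover}, the signs of the three summands can be changed
independently by elements of $H$. In particular, Definition \ref{wide}(i) holds.

Let $w=(w_0,w_1,w_2)\in M$ and $u=(u_0,u_1,u_2)\in M^*$ be nonzero. After
applying a power of $\sigma$ to $w$, we may assume that $w_i\neq0$ and
$u_i\neq0$ for the same index $i$. As $M_0$ is wide and $\rho_i$ is surjective,
we can then apply an element of $H$ to achieve $u_i(w_i)\geqslant5$. Finally,
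changing the signs of the other two components of $w$ if necessary, we make
their contributions to $u(w)$ nonnegative.
\end{proof}

\begin{theorem}\label{main}
Let $k$ be an algebraically closed field of characteristic $2$. The field
$K:=k(C)(M)^\Gamma$ has transcendence degree $r+1$ over $k$, and
\begin{enumerate}[\hskip 3mm\rm(i)]
\item $K(s_1,\dots,s_r)$ is rational, where $s_1,\dots,s_r$ are independent
variables;
\item $K$ is not ruled; in particular, it is not rational.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) We have $k(C)^\Gamma=k(z)$. Let $T$ and $S$ be the $k(z)$-tori with
character lattices $M$ and $\Lambda'$. Then $K$ is the field of rational
functions on $T$. Inducing the isomorphism of Theorem \ref{exist}, we get
$M\oplus\Lambda'\simeq\Lambda'\oplus\Lambda'$, that is,
\begin{equation}\label{TS}
T\times S\simeq S\times S .
\end{equation}
The lattice $\Lambda'$ has a basis that $\Gamma$ permutes up to sign, so it is a
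direct sum of lattices induced from lattices of rank $1$. Hence $S$ is a product
of Weil restrictions of one-dimensional tori along separable extensions. A
one-dimensional torus is an open subset of a smooth projective curve of genus
$0$ with a rational point. Therefore $S$ is rational over $k(z)$. By \eqref{TS},
$K(s_1,\dots,s_r)$ is purely transcendental over $k(z)$, and hence over $k$.

(ii) We check the hypotheses of Theorem \ref{criterion}. The lattice $M$ is wide
by Lemma \ref{induced}. The genus of $C$ is at least $4$. Since $H$ acts freely
on $C$, the stabilizers of points embed in $\Gamma/H\simeq\Z/3$. An element
$\sigma'$ of order $3$ does not lie in the $2$-group $H$, so it permutes $M_0$,
$M_1$, $M_2$ cyclically, and $\rk(1-\sigma')M=8m\geqslant4$.
\end{proof}

The form of Zariski's question in which only one variable is adjoined has a
negative answer too.

\begin{corollary}
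Over every algebraically closed field of characteristic $2$ there is a
nonrational function field $K'$ such that $K'(s)$ is rational.
\end{corollary}

\begin{proof}
Take $K':=K(s_1,\dots,s_i)$, where $i\geqslant0$ is the largest integer for
which this field is not rational.
\end{proof}

The next deduction is made in \cite[Sect.\;2]{Pop11} for characteristic $0$.
Theorem \ref{main} makes it available in characteristic $2$.

\begin{corollary}
Over every algebraically closed field of characteristic $2$, the Cremona group
of rank $2r+1$ contains a torus that is not conjugate to a subgroup of
${\rm GL}_{2r+1}$.
\end{corollary}

\begin{proof}
The torus $\mathbf G_m^r$ acts on the rational field $K(s_1,\dots,s_r)$ by
scaling the variables $s_i$, and its field of invariants is $K$. The field of
invariants of a linear action of a torus, on the other hand, is generated by
algebraically independent Laurent monomials in suitable coordinates, so it is
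rational.
\end{proof}

\begin{remark}
Carry out the construction over $\overline{\F}_2$. The curve $C$ and the action
of $\Gamma$ are then defined over a finite field $\F_q$. The proof of Theorem
\ref{main} gives a variety over $\F_q$ that is stably rational over $\F_q$ and
is not ruled over any extension of $\F_q$.
\end{remark}

\begin{remark}
Theorem \ref{main} implies that the stably rational torus $T$ is not rational
over $k(z)$; compare the conjecture on stably rational tori in \cite{Vos98}.
That weaker statement would not suffice for Zariski's problem over $k$, because
a variety that is not rational over $k(z)$ can have a function field that is
rational over $k$. Case 2 of the proof of Theorem \ref{criterion} is what
excludes this, and it is there that tameness is needed.
\end{remark}

\begin{remark}
The smallest transcendence degree furnished by our estimates is
$12\cdot2^{60}+1$. They are crude, but the method cannot reach threefolds. We do
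not know the least dimension of a stably rational nonrational variety over an
algebraically closed field of characteristic $2$.
\end{remark}

\begin{thebibliography}{BCSS85}

\bibitem[BCSS85]{BCSS85} {\sc A.\;Beauville, J.-L.\;Colliot-Th\'el\`ene,
J.-J.\;Sansuc, P.\;Swinnerton-Dyer}, {\it Vari\'et\'es stablement rationnelles
non rationnelles}, Ann. of Math. (2) {\bf 121} (1985), 283--318.

\bibitem[BK05]{BK05} {\sc M.\;Brion, S.\;Kumar}, {\it Frobenius Splitting
Methods in Geometry and Representation Theory}, Progress in Mathematics,
Vol.\;231 (Birkh\"auser, Boston, 2005).

\bibitem[Ciu24]{Ciu24} {\sc T.\;Ciurca}, {\it Prym varieties and cubic
threefolds over $\Z$}, preprint (2024).

\bibitem[Cre84]{Cre84} {\sc R.\;Crew}, {\it \'Etale $p$-covers in
characteristic $p$}, Compositio Math. {\bf 52} (1984), 31--45.

\bibitem[GX26]{GX26} {\sc T.\;Gong, S.\;Xu}, {\it Irrationality of the first
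stabilization of a complex smooth cubic threefold}, {\tt arXiv:2609.21642}.

\bibitem[HW02]{HW02} {\sc N.\;Hara, K.-i.\;Watanabe}, {\it F-regular and F-pure
rings vs.\;log terminal and log canonical singularities}, J. Algebraic Geom.
{\bf 11} (2002), 363--392.

\bibitem[IM71]{IM71} {\sc V.\;A.\;Iskovskikh, Yu.\;I.\;Manin}, {\it
Three-dimensional quartics and counterexamples to the L\"uroth problem}, Math.
USSR Sb. {\bf 15} (1971), 141--166.

\bibitem[Nag67]{Nag67} {\sc M.\;Nagata}, {\it A theorem on valuation rings and
its applications}, Nagoya Math. J. {\bf 29} (1967), 85--91.

\bibitem[PR94]{PR94} {\sc V.\;Platonov, A.\;Rapinchuk}, {\it Algebraic Groups
and Number Theory} (Academic Press, Boston, 1994).

\bibitem[Pop11]{Pop11} {\sc V.\;L.\;Popov}, {\it Some subgroups of the Cremona
groups}, {\tt arXiv:1110.2410}.

\bibitem[Seg50]{Seg50} {\sc B.\;Segre}, {\it Sur un probl\`eme de M.\;Zariski},
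in: {\it Alg\`ebre et Th\'eorie des Nombres, Paris, $1949$} (CNRS, Paris, 1950),
pp.\;135--138.

\bibitem[Ser58]{Ser58} {\sc J.-P.\;Serre}, {\it Sur la topologie des
vari\'et\'es alg\'ebriques en caract\'eristique $p$}, in: {\it Symposium
Internacional de Topolog\'ia Algebraica} (Mexico City, 1958), pp.\;24--53.

\bibitem[Sha47]{Sha47} {\sc I.\;R.\;Shafarevich}, {\it On $p$-extensions}, Mat.
Sb. {\bf 20} (1947), 351--363 (in Russian).

\bibitem[SB04]{SB04} {\sc N.\;I.\;Shepherd-Barron}, {\it Stably rational
irrational varieties}, in: {\it The Fano Conference} (Univ. Torino, Turin,
2004), pp.\;693--700.

\bibitem[Swa62]{Swa62} {\sc R.\;G.\;Swan}, {\it Projective modules over group
rings and maximal orders}, Ann. of Math. (2) {\bf 76} (1962), 55--61.

\bibitem[Swa83]{Swa83} {\sc R.\;G.\;Swan}, {\it Projective modules over binary
polyhedral groups}, J. Reine Angew. Math. {\bf 342} (1983), 66--172.

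\bibitem[TZ26]{TZ26} {\sc Yu.\;Tschinkel, Z.\;Zhang}, {\it Universal torsors
over quartic del Pezzo surfaces and stable rationality},
{\tt arXiv:2608.20029}.

\bibitem[Vig76]{Vig76} {\sc M.-F.\;Vign\'eras}, {\it Simplification pour les
ordres des corps de quaternions totalement d\'efinis}, J. Reine Angew. Math.
{\bf 286/287} (1976), 257--277.

\bibitem[Vig80]{Vig80} {\sc M.-F.\;Vign\'eras}, {\it Arithm\'etique des
Alg\`ebres de Quaternions}, Lecture Notes in Mathematics, Vol.\;800
(Springer-Verlag, Berlin, 1980).

\bibitem[Vos98]{Vos98} {\sc V.\;E.\;Voskresenski\u{\i}}, {\it Algebraic Groups
and Their Birational Invariants}, Translations of Mathematical Monographs,
Vol.\;179 (Amer. Math. Soc., Providence, 1998).

\bibitem[Zar58]{Zar58} {\sc O.\;Zariski}, {\it On Castelnuovo's criterion of
rationality $p_a=P_2=0$ of an algebraic surface}, Illinois J. Math. {\bf 2}
(1958), 303--315.

\end{thebibliography}

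\end{document}
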